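# Locality of connective constants: use as few bridges as possible

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a one-page proof of the locality theorem of Grimmett and Li for connective constants. Cut a self-avoiding walk into as few bridges as possible. Minimality forces the spans of the pieces to increase and then decrease, and the theorem follows from one generating-function inequality. The proof needs neither unimodularity nor a bound on the height increments, and it allows real heights. In a separate final section we use this extra generality to prove locality for all vertex-transitive graphs.

## 1. Introduction

Graphs are infinite, connected, locally finite, simple and quasi-transitive, with a root $o$. Let $\sigma_n(v)$ be the number of $n$-step self-avoiding walks (SAWs) from $v$, and let $\sigma_n=\max_v\sigma_n(v)$. Since $\sigma_{m+n}\le\sigma_m\sigma_n$, Fekete's lemma gives the *connective constant*
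$$\mu=\lim_n\sigma_n^{1/n}=\inf_n\sigma_n^{1/n}\ge1 .$$
Let $K(G,G')$ be the largest radius at which the rooted balls of $G$ and $G'$ are isomorphic.

Let $h$ be a real function on the vertices, called the height. Let $H\le\operatorname{Aut}(G)$ have finitely many orbits and satisfy
$$h(\gamma u)-h(\gamma v)=h(u)-h(v)\qquad\text{for all }\gamma\in H\text{ and all }u,v. \tag{1}$$
A *ramp* is a SAW of positive length whose first vertex is its unique lowest vertex and whose last vertex is its unique highest vertex.

Grimmett and Li call $(h,H)$ a *graph height function* if, in addition, $h$ is integer-valued, $h(o)=0$, and every vertex has a strictly higher and a strictly lower neighbour. Their class $\mathcal G_{D,R}$ consists of the graphs having a graph height function such that:

- $H$ is unimodular;
- $|h(u)-h(v)|\le D$ for all neighbours $u,v$;
- from each vertex, a ramp of length at most $R$ leads to each $H$-orbit other than its own.

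**Theorem 1** (Grimmett–Li [GL, Theorem 5.1]). *Let $G$ be quasi-transitive and let $G_k\in\mathcal G_{D,R}$. If $K(G,G_k)\to\infty$, then $\mu(G_k)\to\mu(G)$.*

### Previous proofs

The proof in [GL] adapts the method of Hammersley and Welsh [HW]. It splits a walk into two half-space walks, decomposes these recursively, and unfolds them into bridges. Mass transport and the Hardy–Ramanujan partition asymptotics control the multiplicities.

The simplest proof I know of is Lindorfer's [L], which also drops unimodularity; see [G] for a recent account. It reassembles each half-space walk into one upward and one downward bridge. It retains the recursive decomposition, the surgery with its multiplicity count, the partition asymptotics, and a second pass for the quasi-transitive case. It takes its bridge estimates and the deduction of locality from [GL].

On Euclidean lattices, generating functions are known to replace unfolding. See Madras and Slade [MS, (3.1.13)], Duminil-Copin and Smirnov [DS], and Hutchcroft [H1]. I take the product bound in (2) and its optimisation from these works. They too obtain the decomposition through half-space walks.

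### What is new

We allow ties at both ends of a bridge and choose a decomposition with the fewest pieces. This one choice replaces the half-space walks and the recursion. The pieces are then counted where they lie, in their original order and direction. No surgery, mass transport, partition count or bridge constant is needed, and there is no separate quasi-transitive case.

The resulting estimate is also more general. Call $(h,H)$ an **$(M,L)$-height** if $h$ is real-valued, (1) holds, $H$ has at most $M$ orbits, and a ramp of length at most $L$ leads from each vertex to each orbit, its own included.

**Theorem 2.** *If $G$ has an $(M,L)$-height, then for all $n\ge1$,*
$$\sigma_n\le\mu^n\exp\Big(4\sqrt{M\mu^Ln}\Big).$$

Section 2 contains the entire proof of Theorems 1 and 2. It shows that Theorem 1 holds without unimodularity and without the bound $D$. The estimates in [GL] and [L] both depend on $D$.

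Removing $D$ leads to a further result, proved in Section 4.

**Theorem 3.** *For each $\Delta$ there is $C$ such that every vertex-transitive graph of degree $\Delta$ satisfies $\sigma_n\le e^{C\sqrt n}\mu^n$ for all $n$. Hence, if $G,G'$ are two such graphs and $K(G,G')\ge n\ge1$, then $|\log\mu(G)-\log\mu(G')|\le C/\sqrt n$.*

Continuity of $\mu$ on all transitive graphs was conjectured by Benjamini [B, Chapter 4]. To my knowledge, only special cases were known, such as those in [GL], [L], [SXZ] and [H2, Theorem 6.4].

## 2. The proof

Fix an $(M,L)$-height. A SAW $(\omega_0,\dots,\omega_n)$ with $n\ge1$ is a *rising bridge* if
$$h(\omega_0)\le h(\omega_i)\le h(\omega_n)\quad\text{for all }i,$$
and a *falling bridge* if the opposite weak inequalities hold. A *bridge* is either of these, and its *span* is $|h(\omega_n)-h(\omega_0)|$. Every single step is a bridge, so every SAW of positive length can be cut into bridges.

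**Lemma 4.** *Cut a SAW into as few bridges as possible. Their successive spans satisfy, for some $j\le k$,*
$$s_1<\dots<s_j\qquad\text{and}\qquad s_{j+1}>\dots>s_k .$$

*Proof.* Two consecutive rising pieces would merge into one bridge, and so would two falling pieces. Hence the directions alternate.

Suppose that $s_{i-1}\ge s_i\le s_{i+1}$. By symmetry, assume that these three pieces rise from height $y_0$ to $y_1$, fall to $y_2$, and rise to $y_3$. The two inequalities say that $y_0\le y_2$ and $y_1\le y_3$. All three pieces then stay in $[y_0,y_3]$ and merge into one bridge, a contradiction.

Thus $s_{i-1}\ge s_i$ forces $s_i>s_{i+1}$. Let $j$ be the first index with $s_j\ge s_{j+1}$, or $j=k$ if there is none. ∎

**Lemma 5.** *At most $2\mu^{n+L}$ bridges of length $n$ start at any vertex $v$.*

*Proof.* Let $b$ be the number of rising ones. Extend each by a ramp of length at most $L$ ending in $Hv$, and call the result a *block*. For each $u\in Hv$, fix an element of $H$ taking $v$ to $u$. Use these elements to place any $k$ blocks end to end, starting at $v$.

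Apart from its last vertex, a block running from height $y$ to height $y'$ stays in $[y,y')$. The chain is therefore self-avoiding. Its first $n$ steps identify the first block, and the later blocks are identified in turn. Hence
$$b^k\le\sum_{m\le k(n+L)}\sigma_m .$$
Taking $k$th roots and letting $k\to\infty$ gives $b\le\mu^{n+L}$.

The same bound holds for falling bridges, because $(-h,H)$ is also an $(M,L)$-height. Indeed, to descend from $u$ to an orbit $O$, take a ramp from $O$ to $Hu$, move it by $H$ to end at $u$, and reverse it. ∎

**Proof of Theorem 2.** Let $\varepsilon>0$ and $x=e^{-\varepsilon}/\mu$, and give each $m$-step walk weight $x^m$. Fix one vertex in each orbit. Let $Z_s$ be the total weight of the bridges of span $s$ starting at these vertices. Only countably many spans occur, and Lemma 5 gives
$$\sum_sZ_s\le2M\mu^L\sum_{m\ge1}e^{-\varepsilon m}\le\frac{2M\mu^L}{\varepsilon}.$$

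By (1), the bridges of span $s$ from any given vertex weigh at most $Z_s$ in total. So the walks from $v$ made of successive bridges of spans $s_1,\dots,s_k$ weigh at most $Z_{s_1}\cdots Z_{s_k}$. A sequence as in Lemma 4 is determined by the two sets $\{s_1,\dots,s_j\}$ and $\{s_{j+1},\dots,s_k\}$. Summing over all pairs of finite sets gives
$$\sigma_n(v)\,x^n\le\prod_s(1+Z_s)^2\le\exp\big(4M\mu^L/\varepsilon\big). \tag{2}$$
Thus $\sigma_n\le\mu^n\exp(\varepsilon n+4M\mu^L/\varepsilon)$. Take $\varepsilon=2\sqrt{M\mu^L/n}$. ∎

**Proof of Theorem 1.** Choose an integer $L\ge R+1$ such that the $L$-ball about the root of $G$ meets every orbit of $\operatorname{Aut}(G)$. Let $M$ be the size of this ball, and let $\Delta$ be the maximum degree of $G$.

Suppose that $G'\in\mathcal G_{D,R}$ and $K(G,G')\ge L+n$, where $n\ge1$. From any vertex of $G'$, one upward step, followed if necessary by a ramp of length at most $R$, reaches any prescribed orbit. In particular, every orbit meets the $L$-ball about the root of $G'$. So $G'$ has an $(M,L)$-height.

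In both graphs, the maximum defining $\sigma_n$ is attained within distance $L$ of the root. Hence $\sigma_n(G')=\sigma_n(G)\ge\mu(G)^n$, and also $\mu(G')\le\sigma_n(G)^{1/n}\le\Delta$. Theorem 2, applied to $G'$, now gives
$$\mu(G)\exp\Big(-4\sqrt{M\Delta^L/n}\Big)\le\mu(G')\le\sigma_n(G)^{1/n}.$$
Both bounds are independent of $G'$ and tend to $\mu(G)$ as $n\to\infty$. ∎

This completes the proof of the Grimmett–Li theorem. Nothing below is needed for it.

## 3. Two remarks

**The bridge theorems also follow.** The bridges of [GL] are our rising bridges whose first vertex is strictly lowest. Their bridge constant is $\beta(h)=\lim b_m^{1/m}$, where $b_m$ is the minimum over starting vertices of the number of such $m$-step bridges.

In Lemma 5, begin at an arbitrary vertex with a ramp to $Hv$, add $k$ blocks, and pad with upward steps. This gives $b^k\le b_{L+k(n+L)}$, so $b\le\beta(h)^{n+L}$. Theorem 2 therefore holds with $\max\{\beta(h),\beta(-h)\}$ in place of $\mu$. Hence this maximum equals $\mu$, which is the theorem of [L].

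If $H$ is unimodular, mass transport [LP, Corollary 8.11] shows that the total numbers of rising and falling $n$-step bridges from the orbit representatives agree up to a constant factor. Then $\beta(h)=\beta(-h)=\mu$, which is [GL, Theorem 4.3].

**Why we avoid half-space walks.** Let $c_m$ count the $m$-step SAWs that stay strictly above their starting height. The classical splitting gives $\sigma_n\le\sum_m c_{m+1}c_{n-m}$ by reversing part of the walk.

Without unimodularity this inequality can fail, although the arXiv version of [L] uses it in that generality. On the 3-regular tree with height increments $+1,-1,-1$ at each vertex, $c_m\le2^{m/2}$, whereas $\sigma_n=3\cdot2^{n-1}$. Counting every piece forwards avoids this step.

## 4. Application: all transitive graphs

We prove the bound in Theorem 3. Its second assertion follows because $\sigma_n(G)=\sigma_n(G')$.

Let $G$ be transitive of degree $\Delta$, let $\Gamma=\operatorname{Aut}(G)$, and let $g(r)$ be the size of a ball of radius $r$. We use two published results.

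**(A)** [LP, §8.2]. If $\Gamma$ is unimodular, then $\sum_vf(o,v)=\sum_vf(v,o)$ for every $\Gamma$-invariant $f\ge0$ (mass transport). Otherwise, there is a non-constant function $h$ with $h(u)-h(v)=\log(|\Gamma_uv|/|\Gamma_vu|)$ for all $u,v$, where $\Gamma_u$ is the stabiliser of $u$.

**(B)** (Tessera–Tointon [TT, Corollary 2.4]). There are absolute constants $r_0,M_0$ with the following property. If $g(r)\le r^{125}$ for some $r\ge r_0$, then $\Gamma$ has normal subgroups $J\le H$ such that:

- $J$ has finite orbits, and $\Gamma/J$ acts on the set of these orbits with finite stabilisers;
- $[\Gamma:H]\le M_0$, and $H/J$ is finitely generated and nilpotent.

The division into cases by unimodularity and growth follows work on percolation [H2, CMT, EH]. Theorem 2 handles the first two cases.

### Case 1: $\Gamma$ is not unimodular

The function $h$ in (A) satisfies (1) with $H=\Gamma$. Some vertex has a higher neighbour, so every vertex does. Thus $(h,\Gamma)$ is a $(1,1)$-height, and Theorem 2 applies.

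### Case 2: $g(r)\le r^{125}$ for some $r\ge r_0$

Take $J,H$ from (B). We construct an $(M_0,M_0+1)$-height by a harmonic-function argument in the spirit of [GL2].

The finitely generated nilpotent group $H/J$ is infinite, so it maps onto $\mathbb Z$. The resulting homomorphism $\varphi:H\to\mathbb Z$ vanishes on vertex stabilisers, since their images in $H/J$ are finite. With orbit representatives $o_i$, the formula $h_0(\gamma o_i)=\varphi(\gamma)$ defines an unbounded function satisfying (1).

If $h$ satisfies (1), its increment $\nabla h$ is a function on the finite set $\mathcal E$ of $H$-orbits of directed edges. Call $h$ *balanced* if, for every vertex orbit $O$, the increments of the members of $\mathcal E$ starting in $O$ sum to zero.

Minimise $\sum_{e\in\mathcal E}(\nabla(h_0+f)(e))^2$ over $H$-invariant functions $f$. This is a finite-dimensional least-squares problem, and its first-order conditions say that $h_0+f$ is balanced. Since $f$ is bounded, $h_0+f$ is not constant.

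The balanced functions form a real vector space. It is $\Gamma$-invariant because $H$ is normal. By transitivity, for each $O$, those with zero increment on all edges starting in $O$ form a proper subspace. Choose a balanced $h$ outside these finitely many subspaces. Then every vertex has a strictly higher and a strictly lower neighbour.

Let $\mathcal A$ be the set of orbits reachable from a given vertex by walks of non-decreasing height. Sum the balance equations over $\mathcal A$. Edges within $\mathcal A$ cancel with their reversals, while every edge leaving $\mathcal A$ has negative increment. So no edge leaves $\mathcal A$, and $\mathcal A$ contains every orbit. A shortest non-decreasing walk to a given orbit visits no orbit twice, so it is a SAW of length less than $M_0$.

To obtain a ramp from $u$ to $O$, let $O'$ be the orbit of a lower neighbour of a vertex of $O$. Step up from $u$, follow a shortest non-decreasing walk to $O'$, and step up into $O$. This ramp has length at most $M_0+1$, and Theorem 2 applies.

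### Case 3: $\Gamma$ is unimodular and $g(r)>r^{125}$ for all $r\ge r_0$

Here we join two walks of equal length, cut the result unevenly, and use the concavity of the square root. All implicit constants, and the meaning of "large", depend only on $\Delta$. Mass transport gives the following fact.

$(*)$ *In a $\Gamma$-invariant family of $n$-step walks, the number whose $i$th vertex is $v$ depends on neither $i$ nor $v$.*

Let $\rho(n)$ be the least $r\ge0$ with $g(r)\ge n^3$. For large $n$, we have $g(\rho(n))\le(\Delta+1)n^3$ and $\rho(n)\le n^{1/5}$. Call an $n$-step SAW $\alpha$ *open* if
$$\operatorname{dist}(\alpha_0,\alpha_i)>\rho(n)\quad\text{whenever }n^{1/5}<i\le n.$$
Let $a_n$ be the number of open $n$-step SAWs from $o$. Note that $a_0=1$.

**Lemma 6** (joining). *For large $n$, there is $N$ with $|N-2n|\le2n^{1/5}$ and $a_n^2\le e^{O(n^{1/5})}\sigma_N$.*

*Proof.* Fix an open $n$-step SAW $\alpha$ from $o$. At least $n^3a_n$ open $n$-step SAWs $\beta$ start within distance $\rho(n)$ of $o$. By $(*)$, at most $(n+1)^2a_n$ of them meet $\alpha$. As $\alpha$ varies, we therefore obtain at least $a_n^2$ disjoint pairs $(\alpha,\beta)$.

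For each pair, a geodesic from $\alpha_0$ to $\beta_0$ contains a segment from some $\alpha_i$ to some $\beta_j$ whose interior avoids both walks. Openness gives $i,j\le n^{1/5}$. Follow $\alpha$ backwards from $\alpha_n$ to $\alpha_i$, then this segment, then $\beta$ from $\beta_j$ to $\beta_n$. The result is a SAW whose length $N$ satisfies $|N-2n|\le2n^{1/5}$.

This SAW passes within distance $\rho(n)$ of $o$. By $(*)$, there are at most $g(\rho(n))(N+1)\sigma_N$ possibilities for each $N$. The SAW determines $\alpha$ and $\beta$ except for their first $\lfloor n^{1/5}\rfloor$ steps, so it arises from at most $\Delta^{2n^{1/5}}$ pairs. Sum over the $O(n^{1/5})$ values of $N$ and take the largest term. ∎

**Lemma 7** (cutting). *Let $Q\ge1$ and $1\le\lambda\le\Delta$, and suppose that $a_m\le Q\lambda^me^{\sqrt m}$ for all $m$. Then, for large $N$,*
$$\sigma_N\le Q^2\lambda^N\exp\big(\sqrt{2N}-N^{3/10}/20\big).$$

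*Proof.* Let $\omega$ be an $N$-step SAW from $o$. Put
$$t=\lfloor N^{1/25}\rfloor,\qquad F=\{\omega_j:|2j-N|<N^{9/10}\},$$
and let $U$ be the set of vertices within distance $\rho(2N)$ of $\omega$. Then $|U|=O(N^4)$, whereas $g(t)\ge N^5/2$.

We use the averaging argument of Coulhon and Saloff-Coste [CS]. Given $v$, choose $w$ uniformly in the $t$-ball about $v$, and let $P_v$ be a uniformly chosen geodesic from $v$ to $w$. Mass transport gives $\sum_v\mathbb P(z\in P_v)\le t+1$ for every $z$. Choosing $v$ uniformly on $\omega$, we get
$$\mathbb P(P_v\text{ meets }F)\le\frac{|F|(t+1)}{N+1}=O(N^{-3/50}),\qquad\mathbb P(w\in U)=O(1/N).$$
So some geodesic of length at most $t$ joins $\omega$ to a vertex $w\notin U$ and avoids $F$.

Follow this geodesic from $w$ until it first meets $\omega$. Continue along $\omega$ to $\omega_0$ to form a SAW $\alpha$, or to $\omega_N$ to form a SAW $\beta$. The pair $(\alpha,\beta)$ determines $\omega$, and its lengths $p,q$ satisfy
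$$S:=p+q\le N+2t\le2N,\qquad|p-q|\ge N^{9/10}.$$

If $p\ge N^{1/5}$, then $p^{1/5}\ge t$, so every $\alpha_i$ with $i>p^{1/5}$ lies on $\omega$. Since $w\notin U$ and $\rho(p)\le\rho(2N)$, the walk $\alpha$ is open. As it ends at $o$, there are at most $a_p$ choices for it, by $(*)$. If $p<N^{1/5}$, there are at most $\Delta^{N^{1/5}}$ choices.

In either case there are at most $\Delta^{N^{1/5}}Q\lambda^pe^{\sqrt p}$ choices for $\alpha$. Given $\alpha$, the corresponding bound holds for $\beta$, which starts at $\alpha_0$. Finally,
$$\sqrt{2S}-\sqrt p-\sqrt q=\frac{(p-q)^2}{(\sqrt p+\sqrt q)^2(\sqrt{2S}+\sqrt p+\sqrt q)}\ge\frac{(p-q)^2}{2(2S)^{3/2}}\ge\frac{N^{3/10}}{16}.$$
Summing over the $O(N^2)$ pairs $(p,q)$ gives
$$\sigma_N\le Q^2\lambda^N\exp\big(\sqrt{2N}-N^{3/10}/16+O(N^{1/5})\big),$$
which suffices for large $N$. ∎

To finish, note that $\mu\le\Delta-1$, and fix $\lambda\in(\mu,\Delta]$. The sequence $a_m\lambda^{-m}e^{-\sqrt m}$ starts at $1$ and tends to $0$. It therefore attains its maximum $Q\ge1$ at some $m=n$. If $n$ is large, Lemmas 6 and 7 give
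$$Q^2\lambda^{2n}e^{2\sqrt n}=a_n^2\le Q^2\lambda^{2n}\exp\big(2\sqrt n-n^{3/10}/20+O(n^{1/5})\big).$$
This forces $n\le n_1$ for some $n_1=n_1(\Delta)$. Hence $Q\le a_n\le\Delta^{n_1}$, uniformly in $\lambda$.

Apply Lemma 7 once more and let $\lambda\downarrow\mu$. We obtain $\sigma_N\le\Delta^{2n_1}e^{\sqrt{2N}}\mu^N$ for large $N$. The remaining values of $N$ are covered by $\sigma_N\le\Delta^N$ after enlarging $C$. This proves Theorem 3. ∎
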